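\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Hess}{\operatorname{Hess}}

\title{Closing flats and singular geodesics in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask when the flats and the singular geodesics of a closed nonpositively curved manifold are accompanied by closed ones. We first build smooth metrics, in every dimension $n\geq3$, whose universal cover contains a flat slab of codimension one although every closed geodesic is hyperbolic. We then prove a closing theorem for real analytic metrics: in any compact subanalytic family of $k$-flats, the closed flats of the family accumulate on the support of every invariant measure carried by maximal flats. This strengthens the theorem of Bangert and Schroeder and extends it to geodesics. It follows that an analytic metric of nonpositive curvature has Anosov geodesic flow if and only if all its closed geodesics are hyperbolic. Its singular closed geodesics are finite in number, grow exponentially, or are uncountable. In the absence of flat planes, they determine the pressure of the singular set.
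\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about a geodesic flow is learned from its periodic orbits, and one would like to know whether a failure of hyperbolicity is always visible on them. Let $M$ be a closed connected manifold of nonpositive curvature, with universal cover $X$ and fundamental group $\Gamma$. A geodesic is \emph{singular} if it carries a nonzero perpendicular parallel Jacobi field, and $\Sing\subset T^1M$ is the set of vectors tangent to such geodesics. The geodesic flow is Anosov exactly when $\Sing$ is empty \cite{Eb73}, and a closed geodesic is hyperbolic exactly when it is not singular. Singular geodesics are found in flat strips and in \emph{$k$-flats} with $k\geq2$, where a $k$-flat is a totally geodesic copy of $\R^k$ in $X$. A flat is \emph{closed} if its stabilizer in $\Gamma$ acts cocompactly on it, and \emph{maximal} if it lies in no flat of larger dimension.

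For smooth metrics, Cao and Xavier \cite{CX} showed that flat strips in surfaces close up. Constantine, Lafont, McReynolds and Thompson \cite{CLMT} showed in all dimensions that a \emph{fat} $k$-flat, one with a flat neighborhood $\R^k\times B^{n-k}$, forces a closed fat $k$-flat. They also asked whether a flat strip forces uncountably many closed geodesics. They gave counterexamples in odd dimensions, in which the strips are parallel to a closed geodesic with irrational holonomy. For real analytic metrics, Bangert and Schroeder \cite{BS} proved that if $X$ contains a $k$-flat, then it contains a closed one. Their theorem does not say where the closed flats are, and it does not apply to singular geodesics that lie in no flat plane.

Our first result shows that the closing theorem of \cite{CLMT} fails as soon as one direction of the flat neighborhood is removed.

\begin{thmx}\label{thmA}
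Let $M$ be a closed hyperbolic manifold of dimension $n\geq3$ containing an embedded closed totally geodesic surface. Then $M$ carries a $C^\infty$ metric of nonpositive curvature such that:
\begin{enumerate}
\item $X$ contains a totally geodesic flat slab $\R\times B^{n-2}$, and $\Sing$ has positive topological entropy, but
\item every closed geodesic is hyperbolic. In particular there are only countably many closed geodesics, and none of them bounds a flat strip.
\end{enumerate}
\end{thmx}

Such manifolds exist in every dimension, as finite covers of arithmetic manifolds of simplest type \cite{Be}. The proof, in Section \ref{sec:slabs}, makes the curvature normal to the surface vanish over a prescribed set of geodesics.

Our main result is a closing theorem for analytic metrics, in which geodesics and higher dimensional flats are treated together. Let $\F_k$ be the space of orthonormal $k$-frames in $M$ whose lifts are tangent to $k$-flats, so that $\F_1=T^1M$. The group $G=\R^k\rtimes\mathrm{SO}(k)$ acts on $\F_k$ by moving a frame within its flat. A \emph{family of $k$-flats} is a compact $G$-invariant subanalytic subset of $\F_k$. For an analytic metric, $\F_k$ and $\Sing$ are both families.

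\begin{thmx}\label{thmB}
Let $M$ be a closed real analytic manifold of nonpositive curvature, and let $V$ be a family of $k$-flats, $k\geq1$. Let $\nu$ be an $\R^k$-invariant probability measure on $V$ for which almost every flat is maximal. Then every point in the support of $\nu$ is a limit of frames in $V$ that are tangent to closed flats.
\end{thmx}

If $k$ is the largest dimension of a flat, the maximality condition is automatic. In that case every nonempty family contains a closed flat, and every minimal set of $k$-flats is approximated by closed flats from any family containing it. This includes the theorem of \cite{BS}, which we do not use. For locally symmetric spaces and $V=\F_k$, it includes Mostow's theorem that closed flats are dense \cite{Mo}. Taking $k=1$ and $V=\Sing$ leads to a complete description of how many singular closed geodesics there can be.

\begin{corx}\label{corC}
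For a closed real analytic manifold of nonpositive curvature, exactly one of the following holds.
\begin{enumerate}
\item $\Sing$ is empty, and the geodesic flow is Anosov.
\item $\Sing$ is a nonempty finite union of closed orbits.
\item There are countably many singular closed geodesics. The number $N(T)$ of those of length at most $T$ satisfies $\lim \frac1T\log N(T)=h_{\mathrm{top}}(\Sing)>0$.
\item There is a closed flat of dimension at least $2$, and there are uncountably many singular closed geodesics.
\end{enumerate}
In particular, the geodesic flow is Anosov if and only if every closed geodesic is hyperbolic.
\end{corx}

By Theorem \ref{thmA}, the corollary is false for smooth metrics in every dimension $n\geq3$. It was known for analytic rank one surfaces, where $\Sing$ is a finite union of closed orbits \cite[\S10.1]{BCFT}. Schroeder \cite{Sc} described the flats of analytic manifolds of dimension at most $4$.

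Theorem \ref{thmB} is proved in Sections \ref{sec:families} and \ref{sec:closing}. The plan of combining subanalytic geometry with a hyperbolic fixed point argument is due to Bangert and Schroeder. For Anosov flows, invariant submanifolds were studied by Ma\~n\'e \cite{Ma} and Zeghib \cite{Ze}, and analytic invariant sets are central in \cite{FFL}. The difficulty here is that the manifold of flats carrying $\nu$ is not compact, and there is no uniform hyperbolicity on it. We use the monotone quadratic forms of Lewowicz and Wojtkowski \cite{Le,Wo} to close an orbit segment using information at its two ends only, much as Ballmann \cite{Ba} does for rank one geodesics in the full unit tangent bundle.

Two questions are not settled here. We do not resolve the closing problem for $k$-flats of smooth metrics when $k\geq2$ (see \cite{BuM}). In the analytic case, we do not know whether a flat lying outside the supports of all invariant measures must be a limit of closed flats.

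Section \ref{sec:dynamics} contains the applications to thermodynamic formalism and the proof of Corollary \ref{corC}.

\section{Flat slabs that do not close}\label{sec:slabs}

In this section we prove Theorem \ref{thmA}. Let $\Sigma\subset M$ be the given surface. For small $R$, its $R$-neighborhood is the quotient of $\tilde\Sigma\times B$ by $\pi_1(\Sigma)$, where $B$ is the $R$-ball in $\R^{n-2}$, on which $\pi_1(\Sigma)$ acts orthogonally. In polar coordinates on $B$, the hyperbolic metric is $\cosh^2(r)\,g_\Sigma+dr^2+\sinh^2(r)\,d\theta^2$. When $n=3$ the last term is absent.

\subsection{Interpolating functions}
For small $w>0$ there are smooth functions $\tau,\varsigma$ on $[0,R]$ such that
\begin{itemize}
\item $\tau=1$ and $\varsigma=r$ on $[0,w]$;
\item $\tau''>0$ and $\varsigma''>0$ on $(w,R]$;
\item $\tau=\cosh$ and $\varsigma=\sinh$ near $R$.
\end{itemize}
Indeed, let $\beta$ be a cutoff that vanishes exactly on $[0,w]$ and equals $1$ on $[2w,R]$. Fix bump functions $\psi_1,\psi_2$ supported in $(R/2,R)$ whose moments $(\int\psi_i,\int r\psi_i)$ are linearly independent. Put $\tau''=\beta\cosh+a_1\psi_1+a_2\psi_2$, with $a_i$ chosen so that $\tau''$ and $\cosh$ have the same two moments on $[0,R]$. Then $a_i=O(w)$, so $\tau''>0$ on $(w,R]$. The function $\varsigma$ is obtained from $\sinh$ in the same way.

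Let $Z\subset\Sigma$ be any closed set, and let $\phi\geq0$ be a smooth function on $\Sigma$ with zero set $Z$. Let $h(r)$ be smooth, equal to $r^2$ on $[0,R/2]$ and to $0$ near $R$. For $\epsilon>0$ we replace the metric in the tube by
\[
g=f^2g_\Sigma+g_B,\qquad f=\tau(r)+\epsilon\,\phi\,h(r),\qquad g_B=dr^2+\varsigma(r)^2d\theta^2 .
\]

\subsection{Curvature estimates}

\begin{prop}\label{prop:curv}
For small $\epsilon$, the metric $g$ has nonpositive curvature. Its singular geodesics are exactly the projections of the lines $\ell\times\{y\}$, where $|y|\leq w$ and $\ell$ is a complete geodesic of $\tilde\Sigma$ lying over $Z$. Each $\ell\times\{r\leq w\}$ is a totally geodesic flat slab.
\end{prop}

\begin{proof}
Put $u=\log f$. For vector fields $A,A'$ lifted from $B$ and $U,U'$ lifted from $\tilde\Sigma$, we have $\nabla_UA=\nabla_AU=A(u)U$, and the copies of $B$ are totally geodesic. Hence $R(A,A')U=0$, and
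\[
R(U,A)A'=-f^{-1}\Hess_Bf(A,A')\,U,\qquad R(U,U')A=U(Au)\,U'-U'(Au)\,U .
\]
By the Gauss equation, $T\Sigma$ has sectional curvature $\kappa=-f^{-2}(1+\Delta_\Sigma u)-u_r^2$. For small $\epsilon$ we have $\kappa\leq-c$, where $c>0$ does not depend on $\epsilon$.

Write a bivector as $\omega=\omega_B+m+s\,e_1\wedge e_2$, with $\omega_B\in\Lambda^2TB$, $m\in TB\otimes T\Sigma$, and $e_1,e_2$ an orthonormal basis of $T\Sigma$. The quadratic form that gives the sectional curvature is
\[
\mathcal R(\omega)=\mathcal R_B(\omega_B)-f^{-1}\langle(\Hess_Bf\otimes I)m,m\rangle+\kappa s^2+2s\langle b,m\rangle ,
\]
where $b\in\partial_r\otimes T\Sigma$ has norm $|d_\Sigma(f_r/f)|$. The form $\mathcal R_B$ has eigenvalues $-\varsigma''/\varsigma$ and $(1-\varsigma'^2)/\varsigma^2$, so it is zero for $r\leq w$ and negative definite for $r>w$. The form $\Hess_Bf$ has eigenvalues $f_{rr}$ and $f_r\varsigma'/\varsigma$. It equals $2\epsilon\phi I$ for $r\leq w$, and for small $\epsilon$ it is positive definite for $r>w$.

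Since $\phi\geq0$, we have $|d\phi|^2\leq C\phi$, and therefore $|b|^2\leq C'\epsilon^2\phi$. For $r\leq R/2$ we have $f_{rr}\geq2\epsilon\phi$, and for $r\geq R/2$ the function $f_{rr}$ has a positive lower bound independent of small $\epsilon$. Thus $|b|^2\leq cf_{rr}/4f$ everywhere once $\epsilon$ is small, and
\[
\mathcal R(\omega)\leq\mathcal R_B(\omega_B)-\tfrac12f^{-1}\langle(\Hess_Bf\otimes I)m,m\rangle-\tfrac c2s^2\leq0 .
\]
For $\omega\neq0$, equality $\mathcal R(\omega)=0$ requires $r\leq w$ and $s=0$, and also $\phi=0$ if $m\neq0$.

A singular geodesic therefore stays in $\{r\leq w\}$. On this set,
\[
\Hess(r^2/2)(A+U,A+U)=|A|^2+ru_r|U|^2\geq0 .
\]
A bounded convex function on $\R$ is constant, so the velocity of the geodesic is tangent to $\Sigma$. A plane of zero curvature containing this velocity has $m\neq0$, so the geodesic lies over $Z$. At points over $Z$ with $r\leq w$ we have $f=1$ and $df=0$. There the connection agrees with that of the product of $g_\Sigma$ and a Euclidean metric. This shows both that the geodesic has the stated form and that the slabs are flat and totally geodesic.
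\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take a Schottky subgroup of $\pi_1(\Sigma)$ whose limit set has box dimension less than $1/2$. The geodesics joining its limit points give a compact invariant subset of $T^1\Sigma$ of Hausdorff dimension less than $2$. This set contains a finite-to-one image of a suspension of the full $2$-shift. Restricting to a minimal subshift of positive entropy \cite{HK}, we obtain a minimal set $\Lambda\subset T^1\Sigma$ of positive entropy with $\dim_H\Lambda<2$. It contains no closed orbit. Let $Z$ be its projection to $\Sigma$.

Every geodesic in $Z$ is tangent to $\pm\Lambda$. Otherwise the vectors of $\Lambda$ based on a segment of that geodesic would form a set of dimension at least $1$ in a surface transverse to the flow, and we would get $\dim_H\Lambda\geq2$. By Proposition \ref{prop:curv}, the flow on $\Sing$ factors onto the flow on $\pm\Lambda$. So it has positive entropy and no closed orbit. By the flat strip theorem, each free homotopy class contains only one closed geodesic.
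\end{proof}

\section{Analytic families of flats}\label{sec:families}

From now on $M$ is real analytic. In this section we describe the infinitesimal deformations of a flat, and we find a manifold of flats adapted to a given measure.

\subsection{Jacobi fields along flats}
A $k$-frame $\sigma=(v_1,\dots,v_k)$ defines a map $\iota_\sigma(x)=\exp(\sum x_iv_i)$ on $\R^k$. If $\iota_\sigma$ is isometric and totally geodesic on a nonempty open set, then it is so everywhere, by analytic continuation. This has two consequences. First, $\F_k$ is the zero set of an analytic function on the frame bundle. Second, two distinct $k$-flats at finite Hausdorff distance lie in a $(k+1)$-flat, because they bound a flat slab.

The action of $G$ on $\F_k$ is given by $\iota_{\sigma g}=\iota_\sigma\circ g$. Each element of $G$ extends to an analytic diffeomorphism of the frame bundle. We write $\sigma\cdot x$ for the action of $x\in\R^k$.

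Let $S\subset\F_k$ be a $G$-invariant embedded submanifold, and let $\tilde S$ be its preimage over $X$. Then $\tilde S$ is a principal $G$-bundle over a manifold $\cS$ of oriented flats, on which $\Gamma$ acts. A vector in $T_\sigma S$ gives a variation field along $\iota_\sigma$, whose tangential part is a Killing field of $\R^k$. The vectors whose variation field is normal form a subspace $H_\sigma$, and these subspaces are the horizontal spaces of a connection. We identify $H_\sigma$ with a space of normal fields $J$ along the flat $F$ of $\sigma$, and with $T_F\cS$.

Each $J\in H_\sigma$ is a Jacobi field along every line of $F$, so $|J|$ is a convex function on $\R^k$. The norm $\|J\|_x=(|J(x)|^2+|\nabla J(x)|^2)^{1/2}$ is uniformly comparable to the maximum of $|J|$ on the unit ball about $x$. For a unit vector $e\in\R^k$ put $q_{x,e}(J)=\langle J,\nabla_eJ\rangle(x)$. Then
\begin{equation}\label{eq:mono}
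\frac d{dt}|J(x+te)|^2=2q_{x+te,e}(J),\qquad
\frac d{dt}q_{x+te,e}(J)=|\nabla_eJ|^2-\langle R(J,e)e,J\rangle\geq0 .
\end{equation}

\begin{lem}\label{lem:parallel}
The following are equivalent:
\begin{enumerate}
\item for some $x$, the function $t\mapsto q_{x+te,e}(J)$ is constant on an interval;
\item $|J|$ is bounded on some line of direction $e$;
\item $\nabla_eJ=0$ on all of $\R^k$.
\end{enumerate}
\end{lem}

\begin{proof}
Under (1), equation \eqref{eq:mono} gives $\nabla_eJ=0$ on a segment. By analyticity this holds on the whole line, which gives (2). A convex function that is bounded on one line is constant on every parallel line. So (2) gives $q_{x,e}(J)=0$ for all $x$, and then (3) by \eqref{eq:mono}. Clearly (3) implies (1).
\end{proof}

In this case we say that $J$ is \emph{parallel along $e$}. Such fields form the kernel of the nonnegative quadratic form $q_{e,e}-q_{0,e}$. For $S=T^1M$, the determinant of this form is an analytic function whose zero set is $\Sing$. So $\Sing$ is a family, as is also shown in \cite{LL}.

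\subsection{A manifold adapted to a measure}
We use the following facts about subanalytic subsets of compact analytic manifolds \cite{BiM,DM}.
\begin{itemize}
\item They are closed under first-order definitions, and have finitely many connected components.
\item If $A$ has dimension $d$, the points near which $A$ is an analytic $d$-manifold form a subanalytic set, whose complement in $A$ has smaller dimension.
\item A subanalytic map on a subanalytic manifold is $C^1$ outside a closed subanalytic set of smaller dimension.
\end{itemize}
By Lemma \ref{lem:parallel}, being parallel along $e$ can be tested on the unit ball. So all the conditions on $H_\sigma$ that appear below define subanalytic sets.

Let $V$ and $\nu$ be as in Theorem \ref{thmB}, with $\nu$ ergodic. Among the $G$-invariant subanalytic subsets of $V$ of full measure, choose one of least dimension $d$. Let $S$ be the set of points near which it is an analytic $d$-manifold. By ergodicity and the choice of $d$, every $G$-invariant subanalytic subset of $V$ of dimension less than $d$ is null. Hence $\nu(S)=1$, and we have the following principle.

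\begin{quote}
$(*)$ If a $G$-invariant subanalytic condition holds almost everywhere on $S$, then it holds on a $G$-invariant open subanalytic subset of $S$ of full measure.
\end{quote}

We will apply $(*)$ finitely many times, each time replacing $S$ by the smaller set.

\begin{lem}\label{lem:nocenter}
We may assume that for every $\sigma\in S$, no nonzero $J\in H_\sigma$ is parallel along all of $\R^k$.
\end{lem}

\begin{proof}
By ergodicity and $(*)$, we may assume that the space of such fields has constant dimension. As the kernel of a smooth nonnegative form, it is then a smooth subbundle of $T\cS$. Suppose it is nonzero. Then every flat in $\cS$ is the starting point of a nonconstant path of flats whose variation fields have constant length. The flats on this path are at finite Hausdorff distance from each other. So no flat in $\cS$ is maximal, contrary to the hypothesis on $\nu$.
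\end{proof}

\section{The closing theorem}\label{sec:closing}

We first prove a closing lemma on $S$. It immediately gives Theorem \ref{thmB} for $k=1$. For $k\geq2$ it gives a flat invariant under one element of $\Gamma$, and we show in Section \ref{subsec:higher} that this flat is closed.

\subsection{Closing an orbit segment}

\begin{prop}\label{prop:closing}
Let $\sigma\in S$, and let $e\in\R^k$ be a unit vector along which no nonzero field in $H_\sigma$ is parallel. Fix a lift $\tilde\sigma\in\tilde S$. For each $\epsilon>0$ there are a neighborhood $U$ of $\sigma$ in $S$ and a number $T_0$ with the following property. If $\sigma'$ and $\sigma'\cdot Te$ lie in $U$ and $T\geq T_0$, then there are $\gamma\in\Gamma\setminus\{1\}$ and $F\in\cS$ with $\gamma F=F$ such that:
\begin{enumerate}
\item $F$ has a frame within $\epsilon$ of $\tilde\sigma$;
\item the derivative of $\gamma$ on $T_F\cS$ has no eigenvalue of modulus one;
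\item if $k=1$, then $F$ projects to a closed orbit with a period within $\epsilon$ of $T$, which stays $\epsilon$-close to the orbit of $\sigma'$ during $[0,T]$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: estimates at the ends of a segment.}
By Lemma \ref{lem:parallel}, there are a compact neighborhood $K$ of $\sigma$ in $S$ and $\eta>0$ such that, over $K$, both $q_{e,e}-q_{0,e}$ and $q_{0,e}-q_{-e,e}$ are at least $2\eta\|\cdot\|_0^2$.

Call a segment of length $t\geq2$ in a flat of $\cS$ \emph{admissible} if at each endpoint the flat has a frame, lying over $K$, in which $e$ is the forward direction of the segment. Write $q$ and $\|\cdot\|$ for the form and the norm at the initial point, and $q_*$ and $\|\cdot\|_*$ for those at the terminal point. Then
\begin{align}
q(J)\geq-\eta\|J\|^2\ &\Longrightarrow\ q_*(J)\geq\eta\|J\|_*^2\ \text{ and }\ \|J\|_*^2\geq\eta(t-1)\|J\|^2,\label{eq:fwd}\\
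q_*(J)\leq\eta\|J\|_*^2\ &\Longrightarrow\ q(J)\leq-\eta\|J\|^2\ \text{ and }\ \|J\|^2\geq\eta(t-1)\|J\|_*^2.\label{eq:bwd}
\end{align}
To see \eqref{eq:fwd}, note that the form has value at least $\eta\|J\|^2$ after one unit of time, and hence at all later times. Integrating \eqref{eq:mono} gives the second conclusion. The increase during the last unit of time gives the first. Reversing time proves \eqref{eq:bwd}.

\emph{Step 2: nondegeneracy.}
Let $q_{0,e}$ have positive index $p$ and nullity $p_0$ on $H_\sigma$. At frames near $\sigma$ there is a subspace of dimension $p+p_0$ on which $q_{0,e}\geq-\eta\|\cdot\|_0^2$, and there is no subspace of dimension greater than $p$ on which $q_{0,e}\geq\eta\|\cdot\|_0^2$. If $p_0>0$, then \eqref{eq:fwd} shows that a small neighborhood of $\sigma$ has no returns at times $T\geq2$, and there is nothing to prove. So we assume that $p_0=0$.

\emph{Step 3: a contraction inequality.}
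Let $o$ be the base point of $\tilde\sigma$. Choose a chart $z=(z_+,z_-)$ on a small neighborhood $D\subset\cS$ of the flat of $\tilde\sigma$, centered at that flat, so that $q_{0,e}=|dz_+|^2-|dz_-|^2$ at the center. We use the norm $|z|=\max(|z_+|,|z_-|)$.

Given $\sigma'$ and $T$, lift $\sigma'$ to $\tilde\sigma'$ near $\tilde\sigma$, and let $F'$ be its flat. Let $\gamma$ be the element for which $\gamma^{-1}(\tilde\sigma'\cdot Te)$ is near $\tilde\sigma$. On the open set $\Omega=D\cap\gamma D$, which contains $F'$, put $z^*=z\circ\gamma^{-1}$.

For $F\in\Omega$, consider the segment in $F$ from the point nearest to $o$ to the point nearest to $\gamma o$. Its endpoints are close to those of $\iota_{\tilde\sigma'}([0,T]e)$. By convexity of the distance function, the same is true of its directions at the two ends. Thus, if $D$ and $U$ are small and $T\geq3$, the segment is admissible and has length at least $T-1$. Moreover, the forms $q$ and $q_*$ are as close as we wish to $|dz_+|^2-|dz_-|^2$ and $|dz^*_+|^2-|dz^*_-|^2$, uniformly in $T$. Consequently there is $\lambda<1$, independent of $T$, such that on $T_F\cS$
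\[
q\leq-\eta\|\cdot\|^2\ \Longrightarrow\ |dz_+|\leq\lambda|dz_-|,\qquad
q_*\geq\eta\|\cdot\|_*^2\ \Longrightarrow\ |dz^*_-|\leq\lambda|dz^*_+| .
\]
Also $|dz|$ and $|dz^*|$ are uniformly comparable to $\|\cdot\|$ and $\|\cdot\|_*$. We claim that for large $T$,
\begin{equation}\label{eq:cross}
\max(|dz_+|,|dz^*_-|)\leq\lambda\max(|dz^*_+|,|dz_-|)\quad\text{on }T\Omega .
\end{equation}
If the hypothesis of \eqref{eq:fwd} holds, then $|dz^*_-|\leq\lambda|dz^*_+|$ and $|dz|\leq CT^{-1/2}|dz^*_+|$, which proves the claim. The case in which the hypothesis of \eqref{eq:bwd} holds is symmetric. If neither holds, both of the implications displayed above apply, and the claim follows again.

\emph{Step 4: the fixed point.}
Put $\Phi=z-z^*$. By \eqref{eq:cross},
\[
|d\Phi|\geq(1-\lambda)\max(|dz|,|dz^*|) .
\]
So $\Phi$ is a local diffeomorphism on $\Omega$. Lift the path $s\mapsto(1-s)\Phi(F')$ through $\Phi$, starting at $F'$. Along the lift, $z$ and $z^*$ move by at most $|\Phi(F')|/(1-\lambda)$. If $U$ is small, the lift therefore stays in a compact subset of $\Omega$, and it exists up to $s=1$. Its endpoint $F$ satisfies $z(F)=z(\gamma^{-1}F)$, so $\gamma F=F$. We have $|z(F)|\to0$ as $U$ shrinks, which gives (1).

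Suppose that the derivative of $\gamma^{-1}$ at $F$ has a bounded two-sided orbit, and let $m$ be the supremum of $|dz|$ along it. Then \eqref{eq:cross} gives $m\leq\lambda m$, so the orbit is zero. This proves (2).

For $k=1$, the element $\gamma$ translates $F$ by the length of the segment in Step 3. The ends of this segment are close to those of the segment of $\tilde\sigma'$, and (3) follows by convexity.
\end{proof}

\subsection{The case $k=1$}
By the ergodic decomposition, it suffices to prove Theorem \ref{thmB} for ergodic $\nu$. If $k=1$, then Lemma \ref{lem:nocenter} shows that Proposition \ref{prop:closing} applies at every point of $S$. Almost every point is recurrent, and is therefore a limit of closed orbits in $S$.

\subsection{The case $k\geq2$}\label{subsec:higher}
A \emph{wall} of $\sigma\in S$ is a linear hyperplane of $\R^k$ along which some nonzero field in $H_\sigma$ is parallel. Let $E(\sigma)$ be the intersection of the walls, or $\R^k$ if there are none.

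\begin{lem}\label{lem:walls}
There is a unit vector $e$ such that, for almost every $\sigma$, no nonzero field in $H_\sigma$ is parallel along $e$. After shrinking $S$, the following hold everywhere on $S$:
\begin{enumerate}
\item there are finitely many walls, and every field in $H_\sigma$ is parallel along $E(\sigma)$;
\item $E$ is constant along horizontal paths.
\end{enumerate}
\end{lem}

\begin{proof}
The multiplicative ergodic theorem for $\R^k$-actions (see \cite{KK}) gives finitely many linear functionals $\alpha$ on $\R^k$ and an invariant splitting $H_\sigma=\bigoplus H^\alpha_\sigma$, defined almost everywhere. For $J=\sum J_\alpha$, the exponential growth rate of $\|J\|_{te}$ is $\max\{\alpha(e):J_\alpha\neq0\}$.

We first show that the functional $\alpha=0$ does not occur. Let $L\subset H^0$ be a nonzero invariant measurable subbundle, and let $e$ be a unit vector. We claim that almost every fiber of $L$ contains a nonzero field parallel along $e$. If not, then by ergodicity $q_{e,e}-q_{0,e}$ is positive definite on $L$ almost everywhere. It is thus at least $\eta\|\cdot\|_0^2$ over a set $A$ of positive measure, for some $\eta>0$. Take a point that visits $A$ with positive frequency under translation by $e$, in both directions of time. For $J\neq0$ in its fiber, the sequence $a_n=q_{ne,e}(J)$ is strictly increasing, and $a_{n+1}\geq a_n+2\eta|a_n|$ at each visit. If some $a_n$ is positive, the sequence grows exponentially as $n\to\infty$. Otherwise $|a_n|$ grows exponentially as $n\to-\infty$. Both contradict $J\in H^0$, and the claim follows. If $H^0\neq0$, we apply the claim to the $k$ coordinate directions in turn. This produces a nonzero field parallel along $\R^k$, contradicting Lemma \ref{lem:nocenter}.

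Now let $J\in H^\alpha$. The convex function $|J|$ tends to zero along every ray on which $\alpha<0$. It is therefore at most $|J(0)|$ on the closed half-space $\{\alpha\leq0\}$. By Lemma \ref{lem:parallel}, $J$ is parallel along $\ker\alpha$. Conversely, if $J\in H_\sigma$ is parallel along $e$, then $\|J\|_{te}$ is bounded, so $\alpha(e)=0$ whenever $J_\alpha\neq0$. Thus, almost everywhere, the walls are the hyperplanes $\ker\alpha$. Any $e$ outside them satisfies the first assertion, and (1) follows from $(*)$.

Shrinking $S$ again, we may assume that $E$ has constant dimension and is $C^1$. Since $E$ is $\R^k$-invariant, $dE(J)$ is unchanged when we translate the base point of $J\in H^\alpha_\sigma$. Almost every $\sigma$ is recurrent in a fixed direction on which $\alpha<0$. Along the returns, the norm of $J$ tends to zero while $dE$ stays bounded. Hence $dE(J)=0$. So $dE$ vanishes on $H_\sigma$ almost everywhere, and (2) follows from $(*)$.
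\end{proof}

By ergodicity, $E(\sigma)$ is almost everywhere equal to a fixed subspace $E$. Fix $\sigma$ with $E(\sigma)=E$ that satisfies the first assertion of Lemma \ref{lem:walls}, and that is recurrent in the direction $e$ and in the directions of a basis of $E$. Almost every $\sigma$ has these properties. Let $\cS_0$ be the component of $\cS$ containing the flat of a lift $\tilde\sigma$, and let $\Gamma_0$ be its stabilizer in $\Gamma$. The next argument is modeled on Eberlein's treatment of the Euclidean factor of a lattice \cite{Eb83}.

\begin{lem}\label{lem:rotation}
If $\gamma\in\Gamma$ preserves a flat $F\in\cS_0$, then some positive power of $\gamma$ acts on $F$ as a translation.
\end{lem}

\begin{proof}
The linear part of $\gamma|_F$ permutes the finitely many walls of $F$. So a power of it fixes their normal vectors, which span the orthogonal complement of their intersection. It remains to treat the intersection itself, and we may assume that $E\neq0$.

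Along a horizontal path $\sigma_s$ starting at $\tilde\sigma$, the subspace $E(\sigma_s)=E$ is constant, and the variation fields have constant length on it. So the flats $\iota_{\sigma_s}(E)$ are parallel. It follows that $\Gamma_0$ preserves the parallel set $E\times Y$ of $\iota_{\tilde\sigma}(E)$, together with its splitting, and that in each flat of $\cS_0$ the intersection of the walls is the direction of the first factor. By analytic continuation $Y$ is a complete manifold. Thus $\Gamma_0$ is a discrete subgroup of the Lie group $\Isom(E)\times\Isom(Y)$. Since $\gamma\in\Gamma_0$, it suffices to show that $\Gamma_0$ has finite image in $\mathrm O(E)$.

Let $L$ be the closure of the image of $\Gamma_0$ in $\mathrm O(E)\times\Isom(Y)$. Auslander's theorem \cite[Theorem 8.24]{Ra} says that if a discrete subgroup of a Lie group is projected modulo a closed connected solvable normal subgroup, then the closure of its image has solvable identity component. So $L^0$ is solvable, and its preimage $N$ is a solvable normal subgroup of $\Gamma_0$. By the solvable subgroup theorem \cite[II.7.8]{BH}, $N$ is finitely generated and virtually abelian. Choose a characteristic free abelian subgroup $A$ of finite index in $N$.

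Let $v$ be one of the chosen basis vectors of $E$. Recurrence gives $t_j\to\infty$ and $\gamma_j\in\Gamma_0$ with $\gamma_j^{-1}(\tilde\sigma\cdot t_jv)\to\tilde\sigma$. The $\gamma_j$ move a point of $Y$ by a bounded amount, so their images lie in a compact subset of $L$. Hence they lie in finitely many cosets of $N$, and so of $A$. Therefore the $A$-orbits in $E$ accumulate at infinity in the direction $v$.

An abelian group of Euclidean isometries acts by translations on some invariant affine subspace, and its orbits stay within bounded distance of the span of those translations. This span contains every $v$. So $A$ acts on all of $E$ by translations, and they span $E$. Since $\Gamma_0$ normalizes $A$, a subgroup of finite index centralizes $A$ \cite[II.7.1]{BH}. This subgroup has trivial image in $\mathrm O(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Proposition \ref{prop:closing}, applied with $\sigma'=\sigma$, gives flats $F\in\cS_0$ with frames arbitrarily close to $\tilde\sigma$. We show that each of them is closed. By Lemma \ref{lem:rotation}, a power $\delta$ of the corresponding element $\gamma$ translates $F$. By Proposition \ref{prop:closing}(2), $F$ is an isolated fixed point of $\delta$ in $\cS$. Let $\bar\cS$ be the set of flats corresponding to the closure of $S$. Since $S$ is open in its closure, $F$ is also an isolated fixed point in $\bar\cS$.

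Choose a closed ball $B\subset X$ whose translates cover $X$. For each $x\in F$, choose $g_x\in\Gamma$ with $g_xx\in B$. The element $g_x\delta g_x^{-1}$ moves $g_xx$ by a distance that does not depend on $x$. Hence only finitely many elements $\delta'$ arise in this way.

Represent each flat that meets $B$ by its oriented tangent plane at the point nearest to the center of $B$. For each $\delta'$, the $\delta'$-invariant flats of $\bar\cS$ that meet $B$ then form a compact subanalytic set, which has finitely many isolated points. Every $g_xF$ is one of these points, so there are only finitely many flats $g_xF$. If $g_xF=g_yF$, then $g_x^{-1}g_y$ stabilizes $F$ and takes $y$ to within $\operatorname{diam}B$ of $x$. Thus the stabilizer of $F$ acts cocompactly.
\end{proof}

\section{Dynamics of the singular set}\label{sec:dynamics}

Throughout this section, apart from the final proof, we assume that $X$ contains no flat plane. Then every geodesic is a maximal flat, and distinct geodesics in $X$ are never at bounded distance from each other. Let $g^t$ be the geodesic flow. For a compact invariant set $V$, let $P(V,\varphi)$ be the topological pressure of $\varphi$ on $V$. Let $\mathcal P_V(T)$ be the set of closed orbits in $V$, iterates included, with period in $(T-1,T]$. Let $N_V(T)$ be the number of prime closed orbits in $V$ of period at most $T$.

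\begin{thm}\label{thm:dyn}
Let $V\subset T^1M$ be a nonempty compact invariant subanalytic set.
\begin{enumerate}
\item Every ergodic measure on $V$ is a weak$^*$ limit of measures on closed orbits in $V$.
\item For every continuous $\varphi$,
\[
P(V,\varphi)=\limsup_{T\to\infty}\frac1T\log\sum_{c\in\mathcal P_V(T)}e^{\int_c\varphi},
\qquad\text{and}\qquad
h_{\mathrm{top}}(V)=\lim_{T\to\infty}\frac1T\log N_V(T).
\]
\item Either $V$ is a finite union of closed orbits, or $h_{\mathrm{top}}(V)\geq a$, where $a>0$ depends only on $M$.
\end{enumerate}
\end{thm}

The hypothesis $P(\Sing,\varphi)<P(T^1M,\varphi)$ of the uniqueness theorem for equilibrium states in \cite{BCFT} is therefore a condition on closed geodesics. In the examples of Theorem \ref{thmA}, all three conclusions or their consequences for closed orbits fail for $V=\Sing$, since that set contains no closed orbit at all. The counting argument below follows Katok \cite{Ka}, and (3) is in the spirit of Fathi \cite{Fa}.

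\begin{proof}
For (1), apply Proposition \ref{prop:closing}(3) to a point that is both generic and recurrent.

For (2), fix $\delta>0$ much smaller than the injectivity radius. Suppose that two closed orbits have periods in $(T-1,T]$ differing by at most $\delta$, and stay $\delta$-close during $[0,T]$. Then they are freely homotopic, and hence equal. So choosing one vector on each member of $\mathcal P_V(T)$ gives a union of at most $\lceil1/\delta\rceil$ sets that are $(T,\delta)$-separated. This bounds the growth rates in (2) from above by $P(V,\varphi)$ and $h_{\mathrm{top}}(V)$.

For the lower bounds, fix an ergodic measure $\nu$ on $V$, with entropy $h$ and adapted manifold $S$, and fix $\beta\in(0,1)$. Write $B_T(v,r)$ for the Bowen ball. By the Brin--Katok theorem \cite{BK}, for small $\delta$ there is a set $A_0\subset S$ of positive measure such that
\[
\nu(B_T(v,3\delta))\leq e^{-(h-\beta)T}\qquad\text{for all }v\in A_0\text{ and all large }T .
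\]
We also take $\delta$ so small that $\varphi$ varies by less than $\beta$ at distance $\delta$. Choose a point of $S$ in the support of $\nu|_{A_0}$, and let $U$ be the neighborhood given by Proposition \ref{prop:closing} with $\epsilon=\delta$. By the ergodic theorem, there is $A\subset A_0\cap U$ of positive measure such that, for all large $T$, each $v\in A$ returns to $U$ at some time in $[T,(1+\beta)T]$ and satisfies
\[
\Big|\int_0^T\varphi(g^tv)\,dt-T\int\varphi\,d\nu\Big|\leq\beta T .
\]
Each $v\in A$ is then $\delta$-shadowed during $[0,T]$ by a closed orbit $c\subset V$ with period in $[T-1,(1+\beta)T+1]$. This orbit satisfies $\int_c\varphi\geq T\int\varphi\,d\nu-C\beta T$, where $C$ depends only on $\varphi$.

Cut $c$ into $O(T)$ arcs of length at most $\delta$. The points of $A$ whose shadowing orbit starts on a given arc lie in one ball $B_T(v,3\delta)$ with $v\in A$. Hence the number of distinct closed orbits obtained is at least a constant times $T^{-1}e^{(h-\beta)T}$. Their periods fall into $O(T)$ intervals of unit length. Letting $\beta\to0$ and applying the variational principle gives both lower bounds.

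For (3), suppose first that $\dim V=1$. The points at which $V$ is not a $1$-manifold form a finite invariant set, which must be empty. So $V$ is a finite union of closed orbits.

If $\dim V\geq2$, then $V$ contains a short arc transverse to the flow. Lift it to $T^1X$, with base points within $\delta$ of each other. The two endpoints of the corresponding geodesics cannot both be constant along the arc. Reversing time if necessary, the forward endpoints form a connected subset of $\partial X$ with more than one point.

By the flat plane theorem \cite[III.H.1.5]{BH}, $X$ is Gromov hyperbolic. So $\partial X$ has a visual metric comparable to $e^{-a(\xi|\xi')}$, for some $a>0$. A connected set of diameter $d_0$ contains at least $d_0/2r$ points that are $r$-separated. Taking $r=e^{-aT}$, we find at least $d_0e^{aT}/2$ vectors on the arc whose geodesics are pairwise at distance at least $1$ at time $T+C$, with $C$ independent of $T$. Any two of them are at distance exactly $\delta$ at some earlier time, in $X$ and hence in $M$. These vectors are $(T+C,\delta/2)$-separated, so $h_{\mathrm{top}}(V)\geq a$.
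\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Suppose that $X$ contains a flat plane, and let $k\geq2$ be the largest dimension of a flat. The compact set $\F_k$ carries an $\R^k$-invariant probability measure, so Theorem \ref{thmB} gives a closed $k$-flat. Its image in $M$ is finitely covered by a flat torus, and we are in case (4).

Otherwise each free homotopy class contains only one closed geodesic. If $\Sing$ is empty, the flow is Anosov \cite{Eb73}. If it is not, Theorem \ref{thm:dyn} with $V=\Sing$ gives case (2) or case (3). In each of the cases (2), (3) and (4) there is a singular closed geodesic, which proves the last assertion.
\end{proof}

\end{document}
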